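\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\jx}{\langle x\rangle}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{On the critical lifespan problem for semilinear wave equations\\ on Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

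\begin{document}
\maketitle

\begin{abstract}
We study small solutions of $-\Box_g\phi=|\phi|^p$ outside a Kerr black hole with parameters $M$ and $a$, at the critical power $p=1+\sqrt2$. For $|a|\le M$, nonnegative data of size $\ve$ lead to blowup outside the horizon by the time $\exp(C\ve^{-(2+\sqrt2)})$. For $|a|<M$ we prove the matching lower bound $\exp(c\ve^{-(2+\sqrt2)})$ for all smooth compactly supported data, which improves the known bound already for $a=0$. In this range we also remove the sign condition: the upper bound holds whenever the free wave has a nonzero radiation field. The blowup argument extends to a class of time-dependent asymptotically flat spacetimes in every dimension, on which no global solution at the Strauss exponent can radiate.
\end{abstract}

\noindent\textbf{Keywords.} Kerr spacetime, Strauss exponent, lifespan, blowup, radiation field, weighted Strichartz estimate.

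\noindent\textbf{2020 Mathematics Subject Classification} 35L71, 35B44, 35B33, 58J45, 83C57.

\section{Introduction}

The subject of this paper is the lifespan of small solutions of
\begin{equation}\label{eq:main}
\left\{\enspace
\begin{aligned}
&P\phi:=-\Box_g\phi=|\phi|^p,\\
&\phi|_\Sigma=\ve f_0,\quad \nu\phi|_\Sigma=\ve f_1
\end{aligned}\right.
\end{equation}
outside a Kerr black hole. Let $M>0$, $|a|\le M$, and put $\Pi=r^2+a^2$, $\Delta_r=\Pi-2Mr$, $Q=r^2+a^2\cos^2\theta$. In Boyer--Lindquist coordinates the exterior is $r>r_+=M+\sqrt{M^2-a^2}$, the volume element is $dv_g=Q\,dt\,dr\,d\omega$, and
\begin{equation}\label{eq:kerr}
Q\,g^{-1}=-\frac{(\Pi\p_t+a\p_\varphi)^2}{\Delta_r}+\Delta_r\p_r^2+\p_\theta^2+\frac{(\p_\varphi+a\sin^2\theta\,\p_t)^2}{\sin^2\theta}.
\end{equation}
Take a smooth function $0\le\zeta(r)\le1$ that equals $1$ near $r_+$ and $0$ for $r\ge3M$. Define $b(r)\le0$ by $b'=2Mr\zeta/\Delta_r$ and $b(\infty)=0$. Then $t^*=t+b(r)$ is a time function that is regular at the future horizon. In \eqref{eq:main}, $\Sigma=\{t^*=0,\ r>r_+\}$, $\nu$ is its future unit normal, and $f_0,f_1\in C_0^\infty(\Sigma)$ are real. For $1<p\le3$ there is a unique maximal solution in $C([0,T_\ve),H^1)\cap C^1([0,T_\ve),L^2)$, time being measured by $t^*$.

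Our aim is to show that $T_\ve$ is finite at the critical power $p=1+\sqrt2$, and to find the order of $\log T_\ve$ as $\ve\to0$.

\medskip
Three groups of earlier results form the background. The first concerns Minkowski space $\R^{1+n}$. There the critical power is the positive root $p_S(n)$ of
\begin{equation}\label{eq:strauss}
(n-1)p^2-(n+1)p-2=0,
\end{equation}
so $p_S(3)=1+\sqrt2$; see \cite{John,Sid,GLS}. Blowup at $p=p_S(n)$ is proved in \cite{Sch,YZ,Zhou07}. For $n=3$, Zhou \cite{Zhou92} showed that the logarithm of the critical lifespan has order $\ve^{-p(p-1)}=\ve^{-(2+\sqrt2)}$. Upper bounds of the form $\exp(C\ve^{-p(p-1)})$ in higher dimensions are in \cite{TW,ZH,ISW}.

The second group concerns variable coefficients on $\R^n$. Critical blowup is known for exponentially decaying perturbations of the Euclidean metric \cite{WY} and of radial long-range metrics \cite{LW1}, and for the flat operator with damping and a short-range potential \cite{ITW}.

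The third group concerns black holes, where small-amplitude waves were studied in \cite{DR} and blowup in \cite{CG}. The closest results are these.

\begin{known}\label{thmA}
\begin{enumerate}[{\rm(i)}]
\item If $|a|\ll M$ and $p>1+\sqrt2$, small solutions are global \cite{LMSTW}; see also \cite{MW}.
\item If $1<p<1+\sqrt2$, there are arbitrarily small data on Kerr whose solutions blow up \cite{LW2}.
\item If $a=0$ and $p=1+\sqrt2$, then $T_\ve\ge\exp(c\ve^{-2\sqrt2})$ \cite{Wang}, and $T_\ve\le\exp(C\ve^{-(2+\sqrt2)})$ for data with a sign condition \cite{LZ}.
\end{enumerate}
\end{known}

To our knowledge, both of the following questions have remained open.

\begin{problem}
Let $p=1+\sqrt2$. Do small solutions blow up when $a\ne0$? What is the true order of $\log T_\ve$, even for $a=0$?
\end{problem}

The first theorem answers the first question, for every rotation speed up to and including the extremal one.

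\begin{theorem}[Blowup for $p=1+\sqrt2$]\label{thm1}
Let $|a|\le M$ and $p=1+\sqrt2$. Let $f_0,f_1\ge0$, not both zero. Then $T_\ve\le\exp(C\ve^{-(2+\sqrt2)})$ for $0<\ve\le1$.
\end{theorem}

\begin{remark}
The data may be supported anywhere in the exterior, including the ergoregion. The proof excludes even weak solutions, and it uses only a compact subset of $\{r>r_+\}$. So the breakdown takes place strictly outside the horizon.
\end{remark}

We turn to existence and to data without a sign. Suppose a far region carries coordinates $(\tau,x)\in\R\times\R^n$, and write $\rho=|x|$, $\omega=x/\rho$, $u=\tau-\rho$. On Kerr we take $\tau=t$ and $\rho=r_*$ for large $r$, where $dr_*/dr=\Pi/\Delta_r$. Fix a smooth nonincreasing $\eta$ with $\eta=1$ on $(-\infty,1]$, $\eta=0$ on $[2,\infty)$, and $|\eta'|+|\eta''|\le C\eta^{1/p}$. A high power of a standard cutoff has these properties. For $\Theta\in C_0^\infty(\R\times\mathbb S^{n-1})$ and large $V$ set
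\begin{equation}\label{eq:R}
\cR_V(\phi;\Theta)=-\frac1V\iiint\rho^{\frac{n-1}2}\phi\;\Theta(u,\omega)\,\eta'(\tau/V)\,d\tau\,du\,d\omega .
\end{equation}
We say that $\phi$ \emph{radiates} if $\cR_V(\phi;\Theta)\not\to0$ as $V\to\infty$ for some $\Theta$. When the radiation field $\lim_{\tau\to\infty}\rho^{(n-1)/2}\phi$ exists in $L^1_{\rm loc}(du\,d\omega)$, this means that it is not zero. Let $\phi^0$ denote the solution of $P\phi^0=0$ with data $(f_0,f_1)$.

\begin{theorem}[Sharp lifespan for $p=1+\sqrt2$]\label{thm2}
Let $|a|<M$, $p=1+\sqrt2$, and $f_0,f_1\in C_0^\infty(\Sigma)$. There are $c,C>0$ such that the following holds for small $\ve$.
\begin{enumerate}[{\rm(i)}]
\item $T_\ve\ge\exp(c\ve^{-(2+\sqrt2)})$.
\item If $\phi^0$ radiates, then $T_\ve\le\exp(C\ve^{-(2+\sqrt2)})$.
\end{enumerate}
The data for which $\phi^0$ does not radiate lie in a closed hyperplane.
\end{theorem}

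\begin{remark}
Thus $\log T_\ve$ has order $\ve^{-(2+\sqrt2)}$ for an open dense set of data on every subextremal Kerr spacetime. In particular, the upper bound in Theorem~\ref{thmA}(iii) is optimal. We prove no lower bound for $|a|=M$, and no upper bound for non-radiating data.
\end{remark}

The blowup mechanism needs little of the Kerr geometry. Let $\cM_+$ be the future Cauchy development of a spacelike hypersurface $\Sigma$ in a smooth Lorentzian manifold of dimension $1+n$, $n\ge2$. Let $\tau\ge0$ be a smooth function on $\cM_+$ that has timelike gradient and increases to the future. Suppose an open set $\cE\subset\cM_+$ has coordinates $(\tau,x)\in[0,\infty)\times\{|x|>R_0\}$, $R_0\ge1$, with $\Sigma\cap\cE=\{\tau=0\}$. Put $\rho=R_0$ on $\cK=\cM_+\setminus\cE$, and let $m$ be the Minkowski metric. We assume, for some $0<\delta\le1$:
\begin{enumerate}[(A1)]
\item On $\cE$, $\ |g_{\mu\nu}-m_{\mu\nu}|+|g^{\mu\nu}-m^{\mu\nu}|\le C\rho^{-\delta}$ and $|\p g^{\mu\nu}|+|g^{-1}(du,du)|\le C\rho^{-1-\delta}$.
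\item The function $\rho$ is continuous and the sets $\{\tau\le T,\ \rho\le R\}$ are compact. On $\cK$ we have $|g^{-1}(d\tau,d\tau)|+|\Box_g\tau|\le C$, and $\operatorname{vol}(\cK\cap\{\tau\le T\})\le C(1+T)$.
\end{enumerate}
No stationarity, symmetry or nontrapping condition is imposed. A \emph{weak solution} of \eqref{eq:main} on $\{\tau<T\}$ is a function $\phi\in L^p_{\rm loc}$, supported in the causal future of the support of the data, such that
\begin{equation}\label{eq:weak}
\int|\phi|^p\psi\,dv_g+\ve\cD(\psi)=\int\phi\,P\psi\,dv_g,\qquad \cD(\psi)=\int_\Sigma(f_1\psi-f_0\,\nu\psi)\,d\sigma_g,
\end{equation}
for all $\psi\in C_0^\infty(\{\tau<T\})$. The support of $\psi$ may meet $\Sigma$.

\begin{theorem}[Blowup for $p=p_S(n)$]\label{thm3}
Let $n\ge2$, $p=p_S(n)$, $f_0,f_1\in C_0^\infty(\Sigma)$, and assume {\rm(A1), (A2)}.
\begin{enumerate}[{\rm(i)}]
\item A weak solution on all of $\cM_+$ does not radiate.
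\item Let $\cM_+=[0,\infty)\times\Sigma$ with $\Sigma$ connected and $g=-d\tau^2+h$, where $h$ and the coordinates $x$ do not depend on $\tau$. If $f_0,f_1\ge0$ are not both zero and $0<\ve\le1$, there is no weak solution on $\{\tau<T\}$ for $T>\exp(C\ve^{-p(p-1)})$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (ii) covers every metric $h$ whose difference from the Euclidean one, together with its first derivatives, is $O(|x|^{-1-\delta})$. For nonradial perturbations, \cite{WY,LW1} require exponential decay.
\end{remark}

Our strategy is the one that He, Witt and Yin \cite{HWY}, building on \cite{YZ}, used for the generalized Tricomi equation. A separated positive solution of the linear equation gives a lower bound for $\int|\phi|^p$, which is inserted into a Riccati-type inequality for an average. Existence follows from a dyadic space-time estimate and iteration.

At the critical power we use the self-similar test function of \cite{ZH} and the logarithmic averaging of \cite{ISW}. The new point is that this test function need not solve the curved equation. After a time shift by a power of $1/\ve$, all errors caused by the metric are negligible, and such a shift does not affect an exponential lifespan. That a nonzero asymptotic profile forces a lower bound on $\int|\phi|^p$ was used for Schr\"odinger equations in \cite{MiSo}.

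For existence we combine local energy and trace estimates, as in \cite{FW,HMSSZ,LMSTW,Wang}. The gain over \cite{Wang} comes from summing the frequencies in $\ell^p$ instead of $\ell^2$.

\medskip
In \S2 we prove Theorems~\ref{thm1} and \ref{thm3}. The linear estimates on Kerr are derived in \S3, and \S4 uses them to prove Theorem~\ref{thm2}.

\section{Proof of Theorems~\ref{thm1} and \ref{thm3}}

In this section (A1) and (A2) hold, $p=p_S(n)$, $p'=p/(p-1)$, and $0<\ve\le1$. Constants may depend on $g,f_0,f_1$, but not on $\ve$, $T$ or $\phi$. By \eqref{eq:strauss},
\begin{equation}\label{eq:kappa}
\kappa:=n+1-2p'=n-\frac{n-1}2\,p=\frac{n-1}2-\frac1p .
\end{equation}
The last equality gives $p>\frac{n+1}{n-1}$. Hence $\kappa>0$ and $p'<n$. Blowup will be reduced to the following fact.

\begin{lemma}\label{lem:ode}
Let $y$ be locally absolutely continuous on $[1,\sigma_*)$, with $y\ge A\sigma$ and $y^p\le K\sigma^{p-1}y'$ for some $A,K>0$. Then $\sigma_*\le\max\{2,C_{p,K}A^{1-p}\}$.
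\end{lemma}

\begin{proof}
Let $2\le\sigma<\sigma_*$. Integrating $y'y^{-p}$ over $[\sigma/2,\sigma]$ gives $(A\sigma/2)^{1-p}\ge\frac{p-1}{2K}\sigma^{2-p}$.
\end{proof}

We first locate the support of $\phi$. Put $\tilde u=u-K\rho^{-\delta}$. By (A1), for $K$ large and $\rho\ge R_1(K)$,
\[
g^{-1}(d\tilde u,d\tilde u)=g^{-1}(du,du)-2K\delta\rho^{-1-\delta}(1+o(1))<0,\qquad g^{-1}(d\tilde u,d\tau)<0 .
\]
So $\tilde u$ increases along future causal curves in $\{\rho\ge R_1\}$. It is bounded below on $\{\rho=R_1\}$ and on the support of the data. Hence there is $L\ge R_0+2$ such that $u>-L$ on $\operatorname{supp}\phi$ and $\tau<L$ on the support of the data. All integrals below are restricted to $\{u>-L\}$. By (A2), identity \eqref{eq:weak} holds for every $\psi$ that is smooth near $\{u\ge-L\}$ and vanishes for $\tau\ge T'$, for some $T'<T$.

Write $\eta_V=\eta(\tau/V)$ and $\cI(V)=\int_{V\le\tau\le2V}|\phi|^p\,dv_g$. Since $|\Box_g\tau|\le C\rho^{-1-\delta}$,
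\begin{equation}\label{eq:eta}
|P\eta_V|\le C\big(V^{-2}+V^{-1}\rho^{-1-\delta}\big)\,\eta_V^{1/p}\,\mathbf 1_{\{V\le\tau\le2V\}} .
\end{equation}

The first test function is built from the flat solution
\[
\Phi_0(s,x)=\int_{\mathbb S^{n-1}}(s-x\cdot\xi)^{-\kappa}\,d\xi,\qquad |x|<s .
\]
Let $0\le\zeta_0(\rho)\le1$ be smooth, equal to $0$ for $\rho\le R_0+1$ and to $1$ for $\rho\ge R_0+2$. For a parameter $U\ge2L$ set
\[
s=\tau+U,\qquad w=s-\rho,\qquad \Phi=\Phi_0(s,\zeta_0x),\qquad B=s^{-\kappa-\frac1p}\,w^{-\frac1{p'}} .
\]
On $\cK$ this means $\Phi=\Phi_0(s,0)$. On $\{u>-L\}$ we have $U/2\le w\le s$, and so $B\ge s^{-\kappa-1}$.

\begin{lemma}\label{lem:Phi}
On $\{u>-L\}$, uniformly in $U$,
\[
\Phi\approx s^{-\kappa},\qquad |g^{-1}(d\tau,d\Phi)|\le CB,\qquad |P\Phi|\le C\rho^{-1-\delta}B .
\]
\end{lemma}

\begin{proof}
For $\rho\le R_0+2$ we have $|\zeta_0x|\le s/2$. The first and second derivatives of $\Phi_0$ are then $O(s^{-\kappa-1})$, and the claims follow from (A1) and (A2).

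Let $\rho\ge R_0+2$, and let $\vartheta$ be the angle between $\xi$ and $\omega$. Then
\[
s-x\cdot\xi=w+\rho(1-\cos\vartheta)\approx w+s\vartheta^2 .
\]
Since $2\kappa<n-1<2\kappa+2$, we obtain $\Phi\approx s^{-\kappa}$ and
\[
I:=\int_{\mathbb S^{n-1}}(s-x\cdot\xi)^{-\kappa-1}d\xi\le Cw^{-\kappa-1}(w/s)^{\frac{n-1}2}=CB .
\]
In particular $|\p\Phi|\le CB$. Put $k=g^{-1}-m^{-1}$. As $\Phi_0$ solves the flat equation,
\[
P\Phi=-\kappa(\kappa+1)\int_{\mathbb S^{n-1}}(s-x\cdot\xi)^{-\kappa-2}\,k(\ell,\ell)\,d\xi+O(\rho^{-1-\delta}I),\qquad \ell=du+(\omega-\xi)\cdot dx .
\]
Write $\omega-\xi=(1-\cos\vartheta)\omega-\xi^\perp$. The term $k(du,\xi^\perp\cdot dx)$ integrates to zero by symmetry. The remaining terms of $k(\ell,\ell)$ are bounded by
\[
|g^{-1}(du,du)|+C\rho^{-\delta}(1-\cos\vartheta)\le C\rho^{-1-\delta}(s-x\cdot\xi),
\]
because $s-x\cdot\xi\ge\max\{1,\rho(1-\cos\vartheta)\}$. Hence $|P\Phi|\le C\rho^{-1-\delta}I$.
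\end{proof}

The next lemma is the blowup criterion behind all our upper bounds.

\begin{lemma}\label{lem:crit}
Let $\phi$ be a weak solution on $\{\tau<T\}$. Let $0<A\le1$ and $V_0\ge L$, and suppose that $\cI(V)\ge AV^\kappa$ for $V_0\le V<T/2$. Then $T\le V_0\exp(CA^{1-p})$.
\end{lemma}

\begin{proof}
Let $U\ge2V_0$. For $U\le V<T/2$ define
\[
G(V)=\int|\phi|^p\Phi\eta_V\,dv_g,\qquad G_1(V)=\int_{\tau\ge V/2}|\phi|^p\Phi\eta_V\,dv_g .
\]
By \eqref{eq:eta} and Lemma~\ref{lem:Phi},
\[
|P(\eta_V\Phi)|\le C\eta_V^{1/p}B\big(\rho^{-1-\delta}+V^{-1}\mathbf 1_{\{V\le\tau\le2V\}}\big).
\]
By \eqref{eq:kappa}, $B^{p'}\Phi^{1-p'}\approx s^{p'-n}w^{-1}$.

Fix $0<\delta_1<\min\{\delta,n-p'\}$ and let $S\ge U$. We integrate $\rho^{-(1+\delta)p'}s^{p'-n}w^{-1}$ over $S\le s\le2S$. The part $\rho\le S/2$, where $w\ge S/2$, contributes at most
\[
CS^{p'-n}\Big(1+\int_1^S\rho^{n-1-p'-\delta_1}d\rho\Big)\le CS^{-\delta_1}.
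\]
The part $\rho\ge S/2$ contributes at most $CS^{-\delta p'}\log S$. Summing over dyadic $S$ gives the first of the bounds
\[
\int\rho^{-(1+\delta)p'}B^{p'}\Phi^{1-p'}dv_g\le CU^{-\delta_1},\qquad
V^{-p'}\!\!\int_{V\le\tau\le2V}\!\!B^{p'}\Phi^{1-p'}dv_g\le C\Big(1+\log\frac VU\Big).
\]
The second holds because $U/2\le w\le3V$ on its domain of integration. Also $|\cD(\Phi)|\le CU^{-\kappa}$.

Insert $\eta_V\Phi$ into \eqref{eq:weak}, and use the inequalities of H\"older and Young. With $\delta_2=\min\{\delta_1,\kappa\}$ we get
\begin{equation}\label{eq:G}
G(V)\le CU^{-\delta_2}+C\Big(1+\log\frac VU\Big)^{1/p'}G_1(V)^{1/p}.
\end{equation}

Put $\sigma_*=\log\frac T{2U}$ and $y(\sigma)=\int_0^\sigma G_1(Ue^{\sigma'})\,d\sigma'$ for $0\le\sigma<\sigma_*$. The hypothesis gives $G_1(V)\ge cV^{-\kappa}\cI(V/2)\ge c_0A$, so $y\ge c_0A\sigma$. A given point contributes to $G_1(V')$ only if $\tau/2\le V'\le2\tau$, and $\eta_{V'}\le\eta_V$ for $V'\le V$. Hence $y(\sigma)\le(\log4)\,G(Ue^\sigma)$.

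Now choose $U=KV_0A^{-1/\delta_2}$ with a large constant $K$. For $\sigma\ge1$ the first term on the right of \eqref{eq:G} is then absorbed, and $y^p\le C\sigma^{p-1}y'$. Lemma~\ref{lem:ode} gives $\sigma_*\le CA^{1-p}$. Since also $\log(2U/V_0)\le CA^{1-p}$, the claim follows.
\end{proof}

One way to verify the hypothesis of Lemma~\ref{lem:crit} is through a second test function $\psi$ with
\begin{equation}\label{eq:psi}
P\psi=0,\qquad\psi>0,\qquad \psi+|g^{-1}(d\tau,d\psi)|\le C\rho^{-\frac{n-1}2}e^{-u}.
\end{equation}

\begin{lemma}\label{lem:pos}
Assume \eqref{eq:psi} and $\cD(\psi)>0$. If there is a weak solution on $\{\tau<T\}$, then $T\le\exp(C\ve^{-p(p-1)})$.
\end{lemma}

\begin{proof}
Insert $\eta_V\psi$ into \eqref{eq:weak}, with $L\le V<T/2$, and drop the nonlinear term. This gives
\[
\ve\cD(\psi)\le\frac CV\int_{V\le\tau\le2V}|\phi|\,\rho^{-\frac{n-1}2}e^{-u}\,dv_g\le CV^{-\frac{n+1}2+\frac n{p'}}\,\cI(V)^{1/p}=C\big(V^{-\kappa}\cI(V)\big)^{1/p}.
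\]
In H\"older's inequality we used that $e^{-u}\le e^{-V/2}$ for $\rho\le V/2$, and that $\rho\approx V$ elsewhere. Apply Lemma~\ref{lem:crit} with $A=c\ve^p$ and $V_0=L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We first check (A1) and (A2) on $\cM_+=\{t^*\ge0,\ r>r_+\}$. Take $\tau=t-b(r)$, the time reflection of $t^*$, and $\cE=\{r_*>R_0\}$ with $R_0$ large and $x=r_*\omega$. By \eqref{eq:kerr},
\[
Qg^{-1}(d\tau,d\tau)=-\frac{\Pi^2-4M^2r^2\zeta^2}{\Delta_r}+a^2\sin^2\theta<0,\qquad Q\Box_g\tau=-(2Mr\zeta)' .
\]
Both are bounded on $\cK$, because $\Pi^2-4M^2r^2=\Delta_r(\Pi+2Mr)$. On $\{\tau\le T\}$ we have $0\le t^*\le T$ and $-2b\le T$. Since $b\to-\infty$ as $r\to r_+$, this gives the compactness and the volume bound in (A2). On $\cE$ we have $r_*=r+O(\log r)$ and $g^{-1}(du,du)=a^2\sin^2\theta/Q$, so (A1) holds for every $\delta<1$. As $\tau\ge t^*$, the solution of \eqref{eq:main} is a weak solution on $\{\tau<T_\ve\}$.

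Next we construct $\psi$. On functions independent of $\varphi$,
\[
Q\Box_g=-\Big(\frac{\Pi^2}{\Delta_r}-a^2\sin^2\theta\Big)\p_t^2+\p_r\Delta_r\p_r+\Delta_{\mathbb S^2}.
\]
Let $S(\theta)>0$ be the ground state of $-\Delta_{\mathbb S^2}-a^2\sin^2\theta$, with eigenvalue $\Lambda\ge-a^2$. Then $\psi=e^{-t}Y(r)S(\theta)$ solves $P\psi=0$ provided that
\begin{equation}\label{eq:Y}
(\Delta_rY')'=\big(\Pi^2/\Delta_r+\Lambda\big)Y .
\end{equation}
Set $Y=\Pi^{-1/2}e^{r_*}z$, and let dots denote $d/dr_*$. Then \eqref{eq:Y} becomes $\ddot z+2\dot z=Wz$, where
\[
W=\Lambda\Delta_r\Pi^{-2}+\Pi^{-1/2}\frac{d^2\Pi^{1/2}}{dr_*^2}=O(\Delta_rr^{-4}).
\]
Thus $W\in L^1(dr_*)$, and the Volterra equation
\[
z(r_*)=1+\frac12\int_{-\infty}^{r_*}\big(1-e^{-2(r_*-s)}\big)W(s)z(s)\,ds
\]
has a bounded solution. It tends to $1$ at $-\infty$ and to a limit $z_\infty$ at $+\infty$. Moreover $\dot z=O(\Delta_r)$ near $r_+$, so $\p_rz$ is bounded there. In particular $Y,Y'>0$ near $r_+$. The coefficient on the right of \eqref{eq:Y} is positive, so $Y,Y'>0$ for all $r>r_+$.

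We have
\begin{equation}\label{eq:pm}
Qg^{-1}\big(d(t\pm b),d\psi\big)=\Big(\frac{\Pi^2}{\Delta_r}-a^2\sin^2\theta\Big)\psi\pm2Mr\zeta\,\p_r\psi .
\end{equation}
Near $r_+$ the function $r_*-b$ is bounded. So there $\psi=O(e^{-\tau})$ and $\p_r\psi=\Pi\psi/\Delta_r+O(e^{-\tau})$. For the lower sign in \eqref{eq:pm} the singular terms cancel, since $\Pi-2Mr=\Delta_r$. On $\cE$ we have $\psi=e^{-u}\Pi^{-1/2}zS$ and $\zeta=0$. In the compact range of $r$ between these regions, $e^\tau\psi$ is a smooth function of $(r,\theta)$. This proves \eqref{eq:psi}.

For the upper sign, \eqref{eq:pm} is positive, that is, $\nu\psi<0$ on $\Sigma$. Hence $\cD(\psi)>0$. Lemma~\ref{lem:pos} applies, and $p(p-1)=2+\sqrt2$.
\end{proof}

The other way to verify the hypothesis of Lemma~\ref{lem:crit} is through radiation. Put $\delta_3=\min\{\delta,1/p\}$.

\begin{lemma}\label{lem:rad}
Given $\Theta$, there are $C$ and $V_1$ such that, for every function $\phi$,
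\begin{equation}\label{eq:r1}
|\cR_V(\phi;\Theta)|^p\le CV^{-\kappa}\int_{V\le\tau\le2V}|\phi|^p\,dv_g,\qquad V\ge V_1 .
\end{equation}
If $\phi$ is a weak solution on $\{\tau<T\}$, then
\begin{align}
\int_{\tau\le V}|\phi|^p\,dv_g&\le CV^\kappa,&& L\le V<T/2,\label{eq:r2}\\
|\cR_{V'}(\phi;\Theta)-\cR_V(\phi;\Theta)|&\le CV^{-\delta_3},&& V_1\le V\le V'<T/4.\label{eq:r3}
\end{align}
Estimate \eqref{eq:r3} also holds for a solution of $P\phi=0$ that is supported in $\{u>-L\}$ and satisfies \eqref{eq:r2}.
\end{lemma}

\begin{proof}
For fixed $K$ and large $V$, a set $\mathcal S\subset\{V\le\tau\le4V,\ |u|\le K\}$ has volume $O(V^n)$. So
\begin{equation}\label{eq:strip}
V^{-\frac{n+1}2}\int_{\mathcal S}|\phi|\,dv_g\le C\Big(V^{-\kappa}\int_{\mathcal S}|\phi|^p\,dv_g\Big)^{1/p}.
\end{equation}
This gives \eqref{eq:r1}. Next, insert $\eta_V$ into \eqref{eq:weak}. By \eqref{eq:eta} and $p'<n$, we have $\int|P\eta_V|^{p'}\eta_V^{1-p'}dv_g\le CV^\kappa$. Young's inequality then gives \eqref{eq:r2}.

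For \eqref{eq:r3}, choose $\Xi\in C_0^\infty(\R\times\mathbb S^{n-1})$ with $\p_u\Xi=\Theta$ for $u\ge-L$, and put $\psi=\rho^{-(n-1)/2}\Xi(u,\omega)$. The flat wave operator maps $\psi$ to $O(\rho^{-(n+3)/2})$. In $\p_\mu\p_\nu\psi$, the only term of size $\rho^{-(n-1)/2}$ is a multiple of $\p_\mu u\,\p_\nu u$. So (A1) gives $P\psi=O(\rho^{-(n+1)/2-\delta})$. Also, on $\{u>-L\}$,
\[
P(\eta_V\psi)-\eta_VP\psi=2V^{-1}\eta'(\tau/V)\,\rho^{-\frac{n-1}2}\Theta+O\big(V^{-\frac{n+1}2-\delta}\big),
\]
and $dv_g=(1+O(\rho^{-\delta}))\rho^{n-1}d\tau\,du\,d\omega$ on $\cE$.

Let $V\le V'\le2V$ and insert $(\eta_{V'}-\eta_V)\psi$ into \eqref{eq:weak}. The data term vanishes. By \eqref{eq:r2} and \eqref{eq:strip},
\[
|\cR_{V'}-\cR_V|\le CV^{\kappa-\frac{n-1}2}+CV^{-\delta}\le CV^{-\delta_3}.
\]
Dyadic summation gives \eqref{eq:r3}. For $P\phi=0$ the first term is absent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
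(i) By scaling the profiles $f_0,f_1$ we may take $\ve=1$. By \eqref{eq:r3}, $\cR_V(\phi;\Theta)$ has a limit. If the limit is not zero, \eqref{eq:r1} gives $\cI(V)\ge AV^\kappa$ for some $A>0$ and all large $V$. This contradicts Lemma~\ref{lem:crit}.

(ii) Let $F_\pm=\rho^{-(n-1)/2}e^\rho(1\pm\rho^{-\delta/2})$. By (A1), $|d\rho|_h^2=1+O(\rho^{-1-\delta})$ and $\Delta_h\rho=\frac{n-1}\rho+O(\rho^{-1-\delta})$. Hence
\[
(\Delta_h-1)F_\pm=\rho^{-\frac{n-1}2}e^\rho\big(\mp\delta\rho^{-1-\delta/2}+O(\rho^{-1-\delta})\big).
\]
So for $\rho\ge R_1$, with $R_1$ large, $F_+$ is a supersolution and $F_-$ is a subsolution. Extend $F_+$ from this region to a smooth nonnegative function on $\Sigma$. For $K$ large, $\overline F=F_++K$ is a supersolution on $\Sigma$. Likewise $\underline F=\max\{F_--K,0\}$, extended by zero, is a subsolution, and $\underline F\le\overline F$.

Solve $\Delta_hF=F$ on the sets $\{\rho<j\}$ with boundary values $\overline F$, and let $j\to\infty$. This gives a solution with $\underline F\le F\le\overline F$, which is positive by the strong maximum principle. Then $\psi=e^{-\tau}F$ satisfies \eqref{eq:psi}, and $\cD(\psi)=\int_\Sigma(f_0+f_1)F\,d\sigma_g>0$. Apply Lemma~\ref{lem:pos}.
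\end{proof}

\section{Weighted Strichartz estimates for the Kerr wave operator}

From now on $|a|<M$, $p=1+\sqrt2$ and $s=\frac12-\frac1p$. After rescaling $g$ and $\phi$ we may assume $r_+=1$. We use Kerr-star coordinates. That is, we write $t$ for $t^*$, replace $\varphi$ by $\varphi-\int_r^\infty a\zeta\Delta_r^{-1}dr$, and put $x=r\omega$. Then $g$ is smooth and stationary on $\{|x|\ge1\}$. For large $r$ it differs from $m$ by a symbol of order $-1$, and from the rotation-invariant Schwarzschild metric by a symbol of order $-2$.

Write $\p=(\p_t,\nabla)$. Time norms are taken over $[0,T]$, and no constant depends on $T$. With $R$ running over $1,2,4,\dots$ and $A_R=\{R\le\jx<2R\}$, put
\[
\|v\|_{LE}=\sup_RR^{-1/2}\|v\|_{L^2L^2(A_R)},\qquad\|H\|_{LE^*}=\sum_RR^{1/2}\|H\|_{L^2L^2(A_R)} .
\]
We need two known estimates.

\begin{lemma}[{\cite[Theorems 3.1 and 3.2]{DRS}}]\label{lem:DRS}
There is $R_*$ with the following property. If $R>R_*$ and $\phi$ is a solution of $P\phi=F$ on $\{r\ge1\}$ with bounded spatial support, then
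\[
\|\p\phi\|_{L^\infty H^2}+\|\phi\|_{L^2H^2(r\le R)}+\|\p\phi\|_{L^2H^2(R_*\le r\le R)}\le C_R\big(\|\p\phi(0)\|_{H^2}+\|F\|_{L^1H^2}\big).
\]
\end{lemma}

The cited theorems give energy boundedness and integrated decay for $F=0$, with a loss of one derivative confined to a bounded range of $r$. Their slices differ from ours only for bounded $r$, which is harmless by finite-time energy estimates. The case $F\ne0$ follows from stationarity and Duhamel's formula.

\begin{lemma}[\cite{MS,MT}; see also \cite{MST}]\label{lem:MT}
There are $\ve_0,C>0$ with the following property. If $g_1$ is a metric on $\R^{1+3}$ with $|\p^\alpha(g_1-m)|\le\ve_0\jx^{-1/2-|\alpha|}$ for $|\alpha|\le2$, then
\[
\|\p v\|_{L^\infty L^2}+\|\p v\|_{LE}+\|\jx^{-1}v\|_{LE}\le C\big(\|\p v(0)\|_{L^2}+\|\Box_{g_1}v\|_{L^1L^2+LE^*}\big).
\]
\end{lemma}

Let $R_1>R_*$ be large, and such that the data are supported in $\{r<R_1\}$. Cutting off $g-m$ at $r\approx R_1$ gives a stationary metric $g_1$ on $\R^{1+3}$ that equals $g$ for $r\ge R_1$ and satisfies the hypothesis of Lemma~\ref{lem:MT}. Put
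\[
\cL=(g_1^{00})^{-1}\Box_{g_1}=\p_t^2+A^{\mu j}\p_\mu\p_j+A^\mu\p_\mu,\qquad
\|v\|_0=\|v\|_{L^\infty L^2}+\|v\|_{LE},\qquad\|v\|_1=\|\p v\|_0 .
\]

\begin{lemma}\label{lem:dual}
If $\cL v=H\in L^1L^2$ with zero data, then
\[
\|v\|_1\le C\|H\|_{L^1L^2+LE^*},\qquad\|v\|_0\le C\min\big\{\|H\|_{L^1\dot H^{-1}},\ \|\jx H\|_{LE^*}\big\}.
\]
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{lem:MT}. For the second, note that $\cL$ is symmetric with respect to $\varpi\,dt\,dx$, where $\varpi=|g_1^{00}||\det g_1|^{1/2}\approx1$ and $|\nabla\varpi|\le C\jx^{-2}$. Given a test function $J$, solve $\cL z=J$ backwards from zero data at time $T$. Then $\iint vJ\varpi=\iint Hz\varpi$. The time-reversed Lemma~\ref{lem:MT} and Hardy's inequality give
\[
\|\nabla(\varpi z)\|_{L^\infty L^2}+\|\jx^{-1}z\|_{LE}\le C\|J\|_{L^1L^2+LE^*}.
\]
The second bound follows by duality.
\end{proof}

The norm that we want to control is
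\[
\|v\|_{W}=\sup_R\Big(\frac1R\int_0^T\!\!\int_R^{2R}\big(r\|v(t,r\cdot)\|_{L^2(\mathbb S^2)}\big)^p\,dr\,dt\Big)^{1/p}.
\]
We shall use the trace inequality
\begin{equation}\label{eq:trace}
r^2\|f(r\cdot)\|_{L^2(\mathbb S^2)}^2\le2\|f\|_{L^2(\R^3)}\|\nabla f\|_{L^2(\R^3)},
\end{equation}
which follows by integrating $\p_r\|f(r\cdot)\|_{L^2(\mathbb S^2)}^2$ from $r$ to $\infty$. The next lemma is the source of the sharp exponent.

\begin{lemma}\label{lem:sum}
Let $v=\sum_{\la\in2^{\mathbb Z}}v_\la$, with $\|v_\la\|_0\le\la^{-s}c_\la$ and $\|v_\la\|_1\le\la^{1-s}c_\la$. Then $\|v\|_W\le C\|c_\la\|_{\ell^p}$.
\end{lemma}

\begin{proof}
Fix $R$, and give $[0,T]\times[R,2R]$ the measure $R^{-1}dt\,dr$. Put $h_\la=r\|v_\la(t,r\cdot)\|_{L^2(\mathbb S^2)}$. The $LE$ bound gives $\|h_\la\|_2\le C\la^{-s}c_\la$, and \eqref{eq:trace} gives $\|h_\la\|_\infty\le C\la^{1/p}c_\la$. Hence
\[
\|h_\la\|_q\le C\la^{\frac1p-\frac1q}c_\la,\qquad2\le q\le\infty .
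\]
Since $p<3$, we have $(\sum h_\la)^p\le(\sum h_\la^{p/3})^3$. Define $q>p$ by $\frac1q=\frac1p-s$, so that $\frac1q+\frac1p+\frac12=\frac3p$. By H\"older's inequality,
\begin{align*}
\Big\|\sum h_\la\Big\|_p^p&\le6\sum_{\la_1\le\la_2\le\la_3}\big(\|h_{\la_1}\|_q\|h_{\la_2}\|_p\|h_{\la_3}\|_2\big)^{p/3}\\
&\le C\sum_{\la_1\le\la_2\le\la_3}\Big(\frac{\la_1}{\la_3}\Big)^{sp/3}\big(c_{\la_1}^p+c_{\la_2}^p+c_{\la_3}^p\big)\le C\sum_\la c_\la^p.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:far}
Let $\cL v=H+J$ with zero data, where $H,J\in L^1L^2$ have bounded support and $H=0$ for $r<1$. Put $\beta_R=\int_0^T\!\int_R^{2R}\|H(t,r\cdot)\|_{L^2(\mathbb S^2)}\,r\,dr\,dt$. Then
\[
\|v\|_W\le C\|R^{1/p}\beta_R\|_{\ell^p}+C\|\jx^{1+1/p}J\|_{L^2L^2}.
\]
\end{lemma}

\begin{proof}
We treat the two sources separately. First let $J=0$. Let $S_\la$ be the Littlewood--Paley projections in $x$, and let $v_\la$ solve $\cL v_\la=S_\la H$ with zero data. The series $\sum v_\la$ converges to $v$ in the energy norm. By Lemma~\ref{lem:dual}, the hypothesis of Lemma~\ref{lem:sum} holds with $c_\la=C\la^{s-1}\|S_\la H\|_{L^1L^2}$.

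From \eqref{eq:trace} and Bernstein's inequality,
\[
r\|S_\la f(r\cdot)\|_{L^2(\mathbb S^2)}\le C\la^{1/2}\min\{1,\la r\}\|f\|_{L^2}.
\]
By duality, $\|S_\la H\|_{L^1L^2}\le C\la^{1/2}\sum_R\min\{1,\la R\}\beta_R$. Therefore
\[
c_\la\le C\sum_R(\la R)^{-1/p}\min\{1,\la R\}\cdot R^{1/p}\beta_R .
\]
Young's inequality gives $\|c_\la\|_{\ell^p}\le C\|R^{1/p}\beta_R\|_{\ell^p}$.

Now let $H=0$. For $\la=1/R$, let $v_\la$ solve $\cL v_\la=J\mathbf 1_{A_R}$ with zero data. By Lemma~\ref{lem:dual} we may take $c_\la=CR^{3/2-s}\|J\|_{L^2L^2(A_R)}$. Since $\frac32-s=1+\frac1p$ and $\ell^2\subset\ell^p$, the claim follows.
\end{proof}

We return to Kerr. For integers $k\ge1$, let $\|\cdot\|_{(k)}$ be the $H^2$ norm on the cell $[k,k+1]\times\mathbb S^2$ with the product metric $dr^2+d\omega^2$. Let $Z$ stand for any of the fields $\p_j$ and $x_i\p_j-x_j\p_i$. Uniformly in $k$, the norm $\|f\|_{(k)}$ is comparable to the sum over $|\alpha|\le2$ of the $L^2(dr\,d\omega)$ norms of $Z^\alpha f$ on the cell. Define
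\begin{gather*}
\|\phi\|_{X_T}=\sup_R\Big(\frac1R\int_0^T\sum_{R\le k<2R}\big(k\|\phi(t)\|_{(k)}\big)^p\,dt\Big)^{1/p},\\
\gamma_R(F)=\int_0^T\sum_{R\le k<2R}k\|F(t)\|_{(k)}\,dt,\qquad\|F\|_{N_T}=\|R^{1/p}\gamma_R(F)\|_{\ell^p}.
\end{gather*}

\begin{lemma}\label{lem:lin}
Let $P\phi=F$ on $\{r\ge1\}$. Suppose that $F$ has bounded support and that the data are supported in $\{r<R_1\}$. If $R_1$ is large enough, then
\[
\|\p\phi\|_{L^\infty H^2}+\|\phi\|_{X_T}\le C\mathcal N,\qquad\mathcal N:=\|\p\phi(0)\|_{H^2}+\|F\|_{N_T}.
\]
\end{lemma}

\begin{proof}
By H\"older's inequality,
\[
\sum_{|\alpha|\le2}\|Z^\alpha F\|_{L^1L^2}\le C\sum_R\gamma_R(F)\le C\|F\|_{N_T}.
\]
So the left side in Lemma~\ref{lem:DRS}, with $R=4R_1$, is at most $C\mathcal N$. By Hardy's inequality, $\|\phi\|_{L^\infty H^2(r\le4R_1)}\le C\mathcal N$ as well. Since $p>2$, we get $\|\phi\|_{L^pH^2(r\le4R_1)}\le C\mathcal N$. This controls the cells with $k\le2R_1$.

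Let $\chi(r)$ be smooth, equal to $0$ for $r\le R_1$ and to $1$ for $r\ge2R_1$. Put $v=\chi\phi$. For $|\alpha|\le2$, the function $Z^\alpha v$ has zero data and solves
\[
\cL Z^\alpha v=H_\alpha+J_\alpha'+J_\alpha'',
\]
where
\[
H_\alpha=Z^\alpha\big(|g^{00}|^{-1}\chi F\big),\qquad J_\alpha'=Z^\alpha[\cL,\chi]\phi,\qquad J_\alpha''=[\cL,Z^\alpha]v .
\]
The term $J_\alpha'$ is supported in $R_1\le r\le2R_1$, and $\|J_\alpha'\|_{L^2L^2}\le C\mathcal N$ by Lemma~\ref{lem:DRS}.

For $r\ge R_1$, the coefficients of $\p\nabla$ in $[\cL,Z]$ are symbols of order $-2$, and those of $\p$ are symbols of order $-3$. For $Z=\p_j$ this holds because $g-m$ has order $-1$. For rotations it holds because the Schwarzschild operator commutes with them. No term $\p_t^2$ occurs, by the normalization of $\cL$. Hence
\begin{equation}\label{eq:comm}
|J_\alpha''|\le C_0\,r^{-2}\sum_{|\beta|\le2}|\p Z^\beta v|,
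\end{equation}
with $C_0$ independent of $R_1$.

Put $E=\sum_{|\beta|\le2}\|Z^\beta v\|_1$. This is finite, since $v\in CH^3\cap C^1H^2$ has bounded support. As $v=0$ for $r\le R_1$, \eqref{eq:comm} gives $\|J_\alpha''\|_{LE^*}\le CR_1^{-1}E$. By Lemma~\ref{lem:dual},
\[
E\le C_{R_1}\mathcal N+CR_1^{-1}E,
\]
where the last constant is independent of $R_1$. For $R_1$ large we conclude that $E\le C\mathcal N$. Because $1/p'>1/2$, it follows that
\[
\|\jx^{1+1/p}J_\alpha''\|_{L^2L^2}\le C\sum_{|\beta|\le2}\|\jx^{-1/p'}\p Z^\beta v\|_{L^2L^2}\le CE\le C\mathcal N .
\]

By the Cauchy--Schwarz inequality on unit intervals, the numbers $\beta_R$ formed from $H_\alpha$ are at most $C\gamma_R(F)$. Lemma~\ref{lem:far} now gives $\|Z^\alpha v\|_W\le C\mathcal N$. Finally, H\"older's inequality on unit intervals gives $\|v\|_{X_T}\le C\sum_{|\alpha|\le2}\|Z^\alpha v\|_W$. This controls the remaining cells.
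\end{proof}

\section{Proof of Theorem~\ref{thm2}}

We construct the solution by the iteration
\begin{equation}\label{eq:iter}
\left\{\enspace
\begin{aligned}
&P\phi_j=|\phi_{j-1}|^p,\\
&\phi_j|_\Sigma=\ve f_0,\quad\nu\phi_j|_\Sigma=\ve f_1,
\end{aligned}\right.
\end{equation}
starting from $\phi_{-1}=0$. All iterates are supported in $\{r\le C(1+t)\}$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
We prove the two bounds in turn, and then the claim about non-radiating data.

\subsubsection*{Part 1. The lower bound.}

On each three-dimensional cell, $H^2\subset L^\infty\cap W^{1,4}$. Since $p>2$, the chain rule gives $\||\phi|^p\|_{(k)}\le C\|\phi\|_{(k)}^p$, uniformly in $k$. Therefore
\[
R^{1/p}\gamma_R(|\phi|^p)\le CR^{\frac1p+2-p}\|\phi\|_{X_T}^p=C\|\phi\|_{X_T}^p,
\]
because $p^2-2p-1=0$. For $T\ge2$, only $O(\log T)$ dyadic values of $R$ meet the support. Thus
\begin{equation}\label{eq:nl}
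\||\phi|^p\|_{N_T}\le C(\log T)^{1/p}\|\phi\|_{X_T}^p .
\end{equation}
Put $M_j=\|\p\phi_j\|_{L^\infty H^2}+\|\phi_j\|_{X_T}$. By Lemma~\ref{lem:lin} and \eqref{eq:nl},
\[
M_j\le C_1\ve+C_1(\log T)^{1/p}M_{j-1}^p .
\]
Choose $T=\exp(c\ve^{-p(p-1)})$, with $c$ so small that $C_1(\log T)^{1/p}(2C_1\ve)^{p-1}\le\frac12$. By induction, $M_j\le2C_1\ve$ for all $j$.

In particular, the $\phi_j$ are uniformly bounded in $L^\infty$. Let $d_j(t)$ be the $H^1\times L^2$ norm of $(\phi_j-\phi_{j-1},\p_t\phi_j-\p_t\phi_{j-1})$ at time $t$. The energy inequality gives $d_{j+1}(t)\le C_T\int_0^td_j$. So the $\phi_j$ converge in $CH^1\cap C^1L^2$ to a solution $\phi$ on $[0,T]$. By interpolation they also converge in $CH^2$, and hence $\|\phi\|_{X_T}\le2C_1\ve$. This proves (i).

Applying Lemma~\ref{lem:lin} and \eqref{eq:nl} once more, we obtain
\begin{equation}\label{eq:approx}
\|\phi-\ve\phi^0\|_{X_{T'}}\le C\ve^p(\log T')^{1/p},\qquad2\le T'\le T .
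\end{equation}

\subsubsection*{Part 2. The upper bound for radiating data.}

We use $\tau$, $\rho$, $u$ and $\psi$ from the proof of Theorem~\ref{thm1}. Here $\kappa=3-p$. For any $f$,
\[
\int_{t^*\le V,\ R\le r\le2R}|f|^p\,dv_g\le CR^{3-p}\|f\|_{X_V}^p .
\]
Recall that $\tau\ge t^*$. So if $f$ is supported in $\{u>-L\}$, summation over $R\le CV$ gives
\begin{equation}\label{eq:XL}
\int_{\tau\le V}|f|^p\,dv_g\le CV^\kappa\|f\|_{X_V}^p,\qquad V\ge L .
\end{equation}
By Lemma~\ref{lem:lin}, $\|\phi^0\|_{X_V}\le C$ for all $V$. Thus $\phi^0$ satisfies \eqref{eq:r2}, and by Lemma~\ref{lem:rad} the limit $\ell=\lim_{V\to\infty}\cR_V(\phi^0;\Theta)$ exists. If $\phi^0$ radiates, we may choose $\Theta$ with $\ell\ne0$.

Let $V_0=\ve^{-2/\delta_3}$. For small $\ve$, the time $4V_0$ is below the bound of Part 1. By \eqref{eq:r1}, \eqref{eq:approx} and \eqref{eq:XL},
\[
\cR_{V_0}(\phi;\Theta)=\ve\,\cR_{V_0}(\phi^0;\Theta)+O\big(\ve^p|\log\ve|^{1/p}\big)=\ve\ell+o(\ve).
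\]
By \eqref{eq:r3}, $\cR_V(\phi;\Theta)$ differs from this value by $O(\ve^2)$ for all $V_0\le V<T_\ve/4$. Then \eqref{eq:r1} gives $\cI(V)\ge c\ve^pV^\kappa$ in this range. Lemma~\ref{lem:crit}, applied with $T=T_\ve/2$, yields
\[
T_\ve\le2V_0\exp\big(C\ve^{-p(p-1)}\big)\le\exp\big(C'\ve^{-(2+\sqrt2)}\big).
\]
This proves (ii).

\subsubsection*{Part 3. Non-radiating data.}

For $V\ge L$ we have $\cD(\psi)=\int\phi^0P(\eta_V\psi)\,dv_g$. Let $\zeta_K(u)$ be a compactly supported cutoff that equals $1$ on $[-L,K]$, and split the integral by $1=\zeta_K+(1-\zeta_K)$. On the support of $\zeta_K$, as $V\to\infty$,
\[
P(\eta_V\psi)=-2V^{-1}\rho^{-1}e^{-u}\big(z_\infty S\,\eta'(\tau/V)+o(1)\big)\mathbf 1_{\{V\le\tau\le2V\}} .
\]
By \eqref{eq:strip} and \eqref{eq:XL}, the first piece is therefore $2z_\infty\cR_V(\phi^0;\zeta_Ke^{-u}S)+o(1)$. By \eqref{eq:psi}, \eqref{eq:XL} and H\"older's inequality as in Lemma~\ref{lem:pos}, the second piece is $O(e^{-K})+o(1)$.

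If $\phi^0$ does not radiate, we let $V\to\infty$ and then $K\to\infty$, and find $\cD(\psi)=0$. Since $\psi>0$, this equation defines a closed hyperplane in the space of data.
\end{proof}

\end{document}
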